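\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\E{\mathrm E}
\def\P{\mathrm P}
\def\e{\mathrm e}
\def\d{\mathrm d}
\def\cE{\mathcal E}
\def\cR{\mathcal R}
\def\cL{\mathcal L}
\def\br{\bar\rho}
\def\osc{\mathrm{osc}}
\def\Re{\mathrm{Re}\,}
\def\tmix{t_{\rm mix}}
\def\trel{t_{\rm rel}}
\newcommand{\pf}[1]{\medskip\noindent{\it #1}}
\newcommand{\hd}[1]{\medskip\noindent{\bf #1}}
\def\qed{\hfill$\Box$}

\begin{document}

\title{Mixing time and scaling transition\\ for non-integrable driven lattice gases on a ring}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\bf Abstract.} We prove that every irreducible finite-range exclusion process with non-zero drift, on a ring of $N$ sites at positive density, has mixing time of order $N^{3/2}$. This holds in total variation and in the uniform norm, with no logarithmic correction and no cutoff. The result extends to all locally irreducible exclusion dynamics which preserve the Bernoulli measures and have a parabolic flux, and it settles Jara's conjecture for this class. Integrability, attractiveness and the gradient condition are not assumed. Cutting space-time into well-balanced blocks as in \cite{ps}, we deduce that the total current is asymptotically Brownian on all longer time scales.
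\end{quote}

{\small\noindent{\it Keywords:} exclusion process; mixing time; KPZ universality; scaling transition; relative entropy; $m$-dependent approximation}

\section{Introduction}

Pilipauskait\.e and Surgailis \cite{ps} studied sums of nonlinear random fields over rectangles with sides $\lambda$ and $\lambda^\gamma$, where the limit changes at a distinguished exponent $\gamma_0$. Their central limit theorem for $\gamma>\gamma_0$ treats a long rectangle as a chain of {\it well-balanced} blocks of size $\lambda\times\lambda^{\gamma_0}$. The block sums need not be close to Gaussian, but they become $m$-dependent once a moving-average kernel is truncated.

We apply this idea to the space-time rectangles $\Z_N\times[0,N^\gamma]$ of a driven lattice gas on the ring $\Z_N$. Kardar--Parisi--Zhang (KPZ) theory predicts $\gamma_0=3/2$; see \cite{gs}. Here there is no kernel to truncate, and the decoupling of blocks of size $N\times N^{3/2}$ is itself an open problem. Jara conjectured (\cite{ss}, Conjecture~1.4) that a conservative system on the ring with local interactions, positive density and non-vanishing second derivative of the flux has mixing time of order $N^{3/2}$, possibly up to powers of $\log N$.

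Schmid and Sly \cite{ss} proved this for the totally asymmetric simple exclusion process (TASEP), using last passage percolation. Scaling limits of solvable models at times of order $N^{3/2}$ are studied in \cite{bl}, \cite{bl2}, \cite{acs}. For models which are not solvable, the best bounds known to us ignore the drift: $O(N^3)$ by the method of \cite{fill}, and $O(N^2\log N)$ by the logarithmic Sobolev inequality \cite{ly}.

We prove the conjecture for exclusion dynamics with Bernoulli invariant measures whose flux has a {\it constant} non-zero second derivative. This class contains the finite-range exclusion processes with drift, and also non-gradient models and models in which several particles jump at once. Our results are as follows.

\begin{itemize}
\item[(R1)] At time $\tau N^{3/2}$, for any fixed $\tau\in(0,1]$, all transition probabilities are at most $\exp(C\tau^{-4})$ times their equilibrium value.
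\item[(R2)] The total variation mixing time, the uniform mixing time and the $L^2$ relaxation time all have exact order $N^{3/2}$. Cutoff does not occur.
\item[(R3)] The asymptotic variance of the total current has order $N^{3/2}$. On any time scale $t\gg N^{3/2}$, in particular for $t=N^\gamma$ with $\gamma>3/2$, the normalized current tends to Brownian motion.
\end{itemize}

The proof of (R3) follows the block argument of \cite{ps}, with (R2) in place of the truncation. We obtain (R1) and (R2) by comparison with the TASEP. Comparisons of exclusion processes in $L^2$ go back to the sector condition of \cite{var} and to \cite{seth}, \cite{qv}. The interpolation between semigroups in our Proposition~\ref{pL2} is the one used in \cite{qs}. An $L^2$ comparison alone loses a factor $N$ when the process starts from a single configuration. We therefore compare entropy costs along a bridge, in both directions of time, in the spirit of \cite{fol}.

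This requires two new ingredients. One is a pointwise bound on the TASEP transition kernel. We derive it from the formula of \cite{bl}, using the splitting into ground state and excitations of \cite{bl2} and random walk hitting probabilities, which entered the subject in \cite{mqr}. The other is a class of test functions whose gradients stay bounded under the TASEP. It compensates for the fact that the TASEP cannot imitate a backward jump.

Sec.~2 lists the assumptions and the results that we quote. Sec.~3 states the theorems and Sec.~4 gives examples. Sec.~5 and~6 state the kernel bound and the comparison estimates. The proofs occupy Sec.~7 and~8.

\smallskip
{\it Notation.} We fix $\delta\in(0,1/2)$ and consider $k$ particles with $\rho:=k/N\in[\delta,1-\delta]$. Put $n:=N-k$, $\br:=1-\rho$, $\chi:=\rho\br$ and $T:=N^{3/2}$. Positive constants $c,C$ depend only on $\delta$ and the local rates, and $a\asymp b$ means $cb\le a\le Cb$. All statements are for $N$ sufficiently large.

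\section{Assumptions and preliminaries}

Let $A$ be a Markov generator on $\{0,1\}^{\{0,\dots,R\}}$ which conserves the number of particles. Let $A_x$ be its translate to the sites $x,\dots,x+R$. We study the generator $L:=\sum_{x\in\Z_N}A_x$ on the set $\Omega$ of configurations $\eta\in\{0,1\}^{\Z_N}$ with $k$ particles. Write $\nu_p$ for the Bernoulli product measure of density $p$, and $X(\eta):=\sum_x x\eta(x)$ for a configuration on a finite interval.

\hd{Assumption (A1)} There is $R'$ such that, in any configuration, the exchange of $\eta(0)$ and $\eta(1)$ can be effected by transitions of the $A_x$, $|x|\le R'$, each used in either direction.

\hd{Assumption (A2)} For all large $N$, the uniform measure on $\{0,1\}^{\Z_N}$ is invariant for $\sum_xA_x$.

\hd{Assumption (A3)} The flux $j(p):=\nu_p(AX)$ equals $\mathfrak b\,p(1-p)$, $p\in[0,1]$, for some $\mathfrak b\ne0$.

\medskip
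Since $j(0)=j(1)=0$, (A3) says that $j''$ is a non-zero constant. By reflection and a change of time, we take $\mathfrak b=1$ in Sec.~5--8. By (A1) and (A2), $L$ is irreducible and its invariant law is the uniform measure $\pi$ on $\Omega$. Put $\pi_*:=1/|\Omega|$, $P_t:=\e^{tL}$ and
\[
M(t):=\max_{\eta,\xi}P_t(\eta,\xi)/\pi_*,\qquad d(t):=\max_\eta\|P_t(\eta,\cdot)-\pi\|_{\rm TV}.
\]
Both functions are non-increasing. Let $\tmix(\epsilon)$ be the first time at which $d(t)\le\epsilon$. Let $\trel$ be the first time at which $\|P_t-\pi\|\le1/2$, in the operator norm of $L^2(\pi)$. The norm of $P_t-\pi$ is $2d(t)$ on $L^\infty$ and at most $2$ on $L^1$. Hence
\begin{equation}\label{RT}
\|P_t-\pi\|^2\le4d(t),\qquad 2d(it)\le(2d(t))^i,\quad i=1,2,\dots
\end{equation}
For a probability density $m$ put $H(m):=\pi(m\log m)\in[0,N]$.

If $\eta'$ differs from $\eta$ only on an arc of bounded length, then the increment $\nabla X(\eta,\eta')$ of $X$, computed on that arc, is well defined. The {\it total current} $J_t$ is the sum of these increments up to time $t$. We also use expressions $\Phi=\varphi+\lambda X$ with $\varphi:\Omega\to\R$ and $\lambda\in\R$. They enter only through their increments $\nabla\Phi$, as in $L\Phi$ and in
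\[
\cE(\Phi):=\frac{\pi_*}2\sum_{\eta\ne\eta'}L(\eta,\eta')\,\nabla\Phi(\eta,\eta')^2 .
\]
We write $\sigma^2:=\lim_{t\to\infty}{\rm Var}_\pi(J_t)/t$. Martingale decomposition gives $\sigma^2=2\cE(G)$, where $G=g+X$ is chosen so that $LG$ is constant.

In the TASEP each particle jumps one step to the right at rate $1$ if the target is empty. Its characteristics carry the index $0$, as in $L_0,P^0_t,M_0,\cE_0,\sigma_0$. A {\it lift} of $\eta$ is an increasing enumeration $x=(x_i)_{i\in\Z}$ of the particles of its periodic extension, so that $x_{i+k}=x_i+N$. Define the heights
\[
h_i(x):=\rho x_i-i,\qquad h_-(x):=\min_ih_i(x),\qquad h_+(x):=\max_ih_i(x).
\]
Attaching the clocks to the labels $i$ mod $k$ gives the {\it monotone coupling} of lifted TASEPs. It preserves the coordinatewise order and commutes with $x\mapsto x+1$. Attaching them to the sites gives the {\it basic coupling}, under which the Hamming distance does not increase.

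We quote the following results.

\begin{itemize}
\item[(F1)] (\cite{ss}, Theorem 1.1.) $\tmix^0(1/4)\asymp T$.

\item[(F2)] (\cite{bl}, Sec.~5.) Let $Q(w):=w^k(1+w)^n$. For lifts $y,x$ put $c_j:=y_j-j$ and $b_i:=x_i-i$. The transition probability $P_t^0(y,x)$ of the lifted TASEP is the average, over any sufficiently small circle $|z|={\rm const}$, of
\begin{equation}\label{BL}
\det\Big[\sum_{w:\,Q(w)=z}w^{j-i}(1+w)^{c_j-b_i-1}\e^{tw}\frac{Q(w)}{Q'(w)}\Big]_{i,j=1}^k .
\end{equation}
By analyticity, any radius smaller than $\rho^k\br^n$ may be used.

\item[(F3)] (\cite{dem}.) $\sigma_0^2=\frac{Nkn}{(N-1)(2N-1)}\binom{2N}{2k}\binom Nk^{-2}$. In particular $\sigma_0^2\asymp T$.

\item[(F4)] (\cite{joh} and \cite{lr}, Theorem 2.) Let $G(p,p')$ be the largest weight of an up-right path from $p$ to $p'$ in $\Z^2$ with i.i.d.\ standard exponential weights. Put $g(p):=(\sqrt{p_1}+\sqrt{p_2})^2$. If $p_1\asymp p_2\asymp t$ and $0<a\le ct^{2/3}$, then
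\[
\P\big(G(0,p)\ge g(p)+at^{1/3}\big)\le C\e^{-ca^{3/2}},\qquad
\P\big(G(0,p)\le g(p)-at^{1/3}\big)\le C\e^{-ca^3}.
\]

\item[(F5)] (\cite{ly}.) Let $\mu$ be uniform on the configurations with a given number of particles in an interval of length $\ell$. For every $\mu$-density $m$,
\[
\mu(m\log m)\le C\ell^2\sum\nolimits_x\mu\big((\sqrt m(\eta^{x,x+1})-\sqrt m(\eta))^2\big),
\]
where $\eta^{x,x+1}$ is $\eta$ with the values at $x$ and $x+1$ exchanged.

\item[(F6)] (\cite{ser}.) Let $S_i$ be the centered number of ones in $i$ draws without replacement from a population of zeros and ones. Then $\P(\max_{i\le\ell}|S_i|\ge a)\le C\e^{-ca^2/\ell}$.
\end{itemize}

\section{Main results}

Assumptions (A1)--(A3) are in force throughout.

\begin{theorem}\label{t1}
For $3N^{-0.01}\le\tau\le1$ we have $\log M(\tau N^{3/2})\le C\tau^{-4}$.
\end{theorem}

\begin{theorem}\label{t2}
(i) $\trel\asymp N^{3/2}$, and for $t\ge N^{3/2}$,
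\begin{equation}\label{unif}
\max_{\eta,\xi\in\Omega}\Big|\frac{P_t(\eta,\xi)}{\pi(\xi)}-1\Big|\le C\exp(-ctN^{-3/2}).
\end{equation}
(ii) For each $\epsilon\in(0,1/2)$ there are $c_\epsilon,C_\epsilon>0$ such that $c_\epsilon N^{3/2}\le\tmix(\epsilon)\le C_\epsilon N^{3/2}$.

\noindent(iii) For each $\tau>0$ there is $\epsilon\in(0,1/4)$ such that $\tmix(1-\epsilon)\le\tau N^{3/2}$ for all large $N$. In particular, there is no cutoff.
\end{theorem}

The next theorem describes the unbalanced rectangles.

\begin{theorem}\label{t3}
We have $\sigma^2\asymp N^{3/2}$. Let $t_N/N^{3/2}\to\infty$ and $\bar j:=\mathfrak b\,kn/(N-1)$. For the stationary process, the finite-dimensional distributions of
\[
\frac{J_{at_N}-\bar j\,at_N}{\sigma\sqrt{t_N}},\qquad a\ge0,
\]
converge to those of standard Brownian motion as $N\to\infty$. The same holds for arbitrary initial states if the current is counted from time $N^{3/2}$.
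\end{theorem}

\begin{remark}\rm
By \eqref{unif}, every non-zero eigenvalue of $L$ has real part at most $-cN^{-3/2}$. Jara's conjecture also concerns non-parabolic fluxes and non-product invariant measures. We do not prove it in those cases.
\end{remark}

\section{Examples: finite-range and speed-change exclusion}

\hd{Example 1. Finite-range exclusion.} A particle at $x$ jumps to an empty site $x+z$ at rate $p(z)$. Suppose that the support of $p$ is finite and generates the group $\Z$, and that $\mathfrak b:=\sum_zzp(z)\ne0$. The transposition of $0$ and $1$ is a product of transpositions of sites whose difference lies in $\pm{\rm supp}\,p$, which gives (A1). Assumptions (A2) and (A3) are standard. The nearest-neighbor case is the positive density case of the conjecture of Lacoin and Peres recorded in \cite{ss}. For general $p$, particles overtake each other and no exact solution is known.

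\hd{Example 2. Speed change and simultaneous jumps.} Add to Example~1 an exchange across each bond $(x,x+1)$, at a translation-covariant local rate which does not depend on $\eta(x)$ and $\eta(x+1)$. One such rate is $\eta(x-1)\eta(x+2)$. One may also add cyclic permutations of the contents of consecutive sites, at constant rates. Each added local generator preserves every $\nu_p$ and therefore carries no flux. Thus (A1)--(A3) still hold. These models are in general neither gradient nor attractive.

\section{Transition probabilities of the TASEP}

The total variation bound (F1) gives no control of exponentially rare events. Our comparison needs the following pointwise estimate.

\begin{proposition}\label{pT}
For $0<\tau\le1$ we have $\log M_0(\tau T)\le C\tau^{-4}$.
\end{proposition}

We do not claim that the exponent $4$ is optimal.

\section{Comparison with the TASEP}

\begin{proposition}\label{pB}
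We have $L=L_0+B$ with $B=\sum_xB_x$. Here the $B_x$ are the translates of a real matrix which acts on a fixed finite interval $\Lambda\supset\{0,\dots,R\}$, conserves the number of particles, and has zero row sums and zero column sums.
\end{proposition}

A {\it cell} $K$ consists of a site $x$ and a class of configurations in $\Omega$ which agree outside $x+\Lambda$. Cells have bounded size and are connected by nearest-neighbor exchanges. Each transition lies in at least one and at most $C$ cells. Together with (A1) and the Cauchy--Schwarz inequality along paths of bounded length, this gives
\begin{equation}\label{forms}
\cE(\Phi)\asymp\cE_0(\Phi)\asymp\pi_*\sum\nolimits_K(\osc_K\Phi)^2 .
\end{equation}
By Proposition~\ref{pB}, constants can be subtracted from $f$ and from $\Phi$ on each cell without changing $\pi(fB\Phi)$. Therefore
\begin{equation}\label{sector}
|\pi(fB\Phi)|\le C\pi_*\sum\nolimits_K\osc_Kf\ \osc_K\Phi\le C\sqrt{\cE(f)\cE(\Phi)} .
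\end{equation}
Taking $f=1$ shows that $\pi(LX)=\pi(L_0X)=\bar j$.

\begin{proposition}\label{pL2}
$\trel\asymp\trel^0\asymp T$ and $\sigma^2\asymp\sigma_0^2\asymp T$.
\end{proposition}

A {\it controlled process} is a Markov process $\eta_s$ on a compact time interval with jump rates $L(\eta,\eta')u_s(\eta,\eta')$. We require $u_s$ to be positive and continuous in $s$, and $\eta_s$ to have a positive density $m_s$ with respect to $\pi$. With $\phi(u):=u\log u-u+1$, its forward and backward costs are
\[
\alpha_s:=\pi_*\sum_{\eta\ne\eta'}m_s(\eta)L(\eta,\eta')\phi(u_s),\qquad
\beta_s:=\pi_*\sum_{\eta\ne\eta'}m_s(\eta')L(\eta,\eta')\phi\Big(u_s\frac{m_s(\eta)}{m_s(\eta')}\Big).
\]

\begin{proposition}\label{pE}
(i) $\frac{\d}{\d s}H(m_s)=\alpha_s-\beta_s$ and $\cE(\sqrt{m_s})\le\alpha_s+\beta_s$.

\noindent(ii) Let $\Phi_s=\varphi_s+\lambda X$ solve
\begin{equation}\label{HJ}
\partial_s\varphi_s(\eta)+\sum\nolimits_{\eta'\ne\eta}L_0(\eta,\eta')\big(\e^{\nabla\Phi_s(\eta,\eta')}-1\big)=0,\qquad s_1\le s\le s_2.
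\end{equation}
Suppose that $|\nabla\Phi_s|\le\kappa$ along all jumps of the TASEP, where $\kappa\ge1$. Then every controlled process satisfies
\[
\E\big[\varphi_{s_2}(\eta_{s_2})-\varphi_{s_1}(\eta_{s_1})+\lambda(J_{s_2}-J_{s_1})\big]\le C\kappa\int_{s_1}^{s_2}(\alpha_s+\beta_s)\,\d s .
\]
\end{proposition}

Call $\varphi:\Omega\to\R$ {\it $\kappa$-stable} if, for every $s\ge0$, the function $\log P^0_s\e^\varphi$ changes by at most $\kappa$ along any jump of the TASEP. Stable functions suffice to detect entropy.

\begin{proposition}\label{pS}
Let $m$ be a positive probability density on $\Omega$.

\noindent(i) There is a $(3\log N)$-stable $\varphi$ with $\pi(\e^\varphi)\le2$ and $H(m)\le\pi(m\varphi)$.

\noindent(ii) If $m\le\exp(N^{0.05})$, there is a $2$-stable $\varphi$ with $\pi(\e^\varphi)\le2$ and
\[
H(m)\le\pi(m\varphi)+CN^{1.4}\cE(\sqrt m)+1 .
\]
\end{proposition}

\section{Proofs of Theorems \ref{t1}--\ref{t3}}

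\pf{Proof of Theorem \ref{t1}.} Fix $\eta,\xi$ and $t>0$. Put $Z:=P_t(\eta,\xi)/\pi_*$ and $z:=\log Z$. We may assume that $z$ exceeds a large constant $z_0$. Let
\[
f_s:=P_s(\eta,\cdot)/\pi_*,\qquad v_s:=P_{t-s}(\cdot,\xi)/\pi_* .
\]
On compact subintervals of $(0,t)$, the bridge from $\eta$ to $\xi$ is a controlled process with $m_s=f_sv_s/Z$ and $u_s(\eta',\eta'')=v_s(\eta'')/v_s(\eta')$. Define
\[
a(s):=\pi(m_s\log v_s)-z,\qquad b(s):=\pi(m_s\log f_s)-z .
\]
Then $H(m_s)=z+a(s)+b(s)$ and $a(0+)=b(t-)=0$. The equation $\partial_sv_s=-Lv_s$ gives $a'=\alpha$, so $b'=-\beta$ by Proposition~\ref{pE}(i). Hence $a,b\ge0$, and $F:=b-a$ satisfies
\begin{equation}\label{F}
F'=-(\alpha+\beta),\qquad r(s):=z+|F(s)|\le H(m_s).
\end{equation}

Take $\tau\in(0,1]$ with $[s,s+2\tau T]\subset(0,t)$, and put $\Delta:=F(s)-F(s+2\tau T)$. There is $s'\in[s+\tau T,s+2\tau T]$ with $\cE(\sqrt{m_{s'}})\le\Delta/(\tau T)$. Choose $\varphi$ for $m_{s'}$ by Proposition~\ref{pS}. The function $\varphi_{s''}:=\log P^0_{s'-s''}\e^\varphi$ solves \eqref{HJ} on $[s,s']$ with $\lambda=0$, and $\varphi_s\le\log(2M_0(\tau T))$. Since $r(s)\le H(m_{s'})+\Delta$, Propositions~\ref{pT} and~\ref{pE}(ii) give
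\begin{equation}\label{step}
r(s)\le C_*\tau^{-4}+C_*\kappa\Delta
\end{equation}
for a constant $C_*\ge1$. Here $\kappa=3\log N$ is always allowed. We may take $\kappa=2$ if $m_{s'}\le\exp(N^{0.05})$ and $\tau T\ge N^{1.4}$.

Set $z_0:=2C_*$. Start at the left end of a compact interval $I\subset(0,t)$ and make steps $s\to s+2\tau T$ with $\tau:=(2C_*/r(s))^{1/4}\le1$, as long as they fit into $I$. By \eqref{step}, each step lowers $F$ by at least $r(s)/(2C_*\kappa)$. As $F$ is monotone, at most $C\kappa$ steps start with $r(s)\in[2^iz,2^{i+1}z)$, for each $i\ge0$. Each of these has length at most $CT(2^iz)^{-1/4}$. Summing over $i$, and adding the step which does not fit, we get
\begin{equation}\label{length}
|I|\le C\kappa Tz^{-1/4}.
\end{equation}

With $\kappa=3\log N$ and $I\uparrow(0,t)$, this yields $\log M(t)\le z_0\vee C(T\log N/t)^4$. In particular $M(t_*)^2\le\exp(N^{0.05})$ for $t_*:=N^{1.49}$.

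Now let $t\ge3t_*$ and $I=[t_*,t-t_*]$. On $I$ we have $m_s\le M(t_*)^2\le\exp(N^{0.05})$. By \eqref{F}, $r(s)\le N^{0.05}$, so every step has $\tau T\ge N^{1.4}$. Thus \eqref{length} holds with $\kappa=2$, and $\log M(t)\le z_0\vee C(T/t)^4$. \qed

\pf{Proof of Theorem \ref{t2}.} The order of $\trel$ is given by Proposition~\ref{pL2}. The densities $P_T(\eta,\cdot)/\pi_*$ and $P_T(\cdot,\xi)/\pi_*$ have squared $L^2$ norms at most $M(T)\le C$. Hence
\[
|P_{2T+t}(\eta,\xi)/\pi_*-1|\le M(T)\|P_t-\pi\|\le C\e^{-ct/T}.
\]
Together with $M(T)\le C$, this proves \eqref{unif} and the upper bound in (ii). By \eqref{RT}, $\trel\le C_\epsilon\tmix(\epsilon)$ for $\epsilon<1/2$, which gives the lower bound. Finally, $\sum_\xi P_t(\eta,\xi)\wedge\pi_*\ge1/M(t)$, so $d(t)\le1-1/M(t)$. Thus (iii) follows from Theorem~\ref{t1}. As $\tau$ is arbitrary and $\tmix(1/4)\ge cT$, cutoff is impossible. \qed

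\medskip
The block argument needs the moments of a single well-balanced block.

\begin{lemma}\label{lM}
For $s\le T$ we have $\E_\pi\exp(c|J_s-\bar js|/T)\le C$.
\end{lemma}

\noindent{\it Proof.} Consider first the TASEP. Let $\bar h:=k^{-1}\sum_{i=1}^kh_i$. Then $J_s/N$ is the increment of $\bar h$, and its mean rate is $\nu:=\bar j/N$. The gaps between labelled particles form a Markov chain. The uniform law is invariant for it, and also for the leftward TASEP. Let $\tilde x$ have uniform gaps, and put
\[
D(x,\tilde x):=\min_i\big(h_i(x)-h_i(\tilde x)\big),\qquad \Gamma(x):=\E\big[D(x,\tilde x)+\bar h(\tilde x)\big].
\]
By (F6), $|\Gamma-h_-|\le C\sqrt N$.

Moving $x_i$ to the right, or $\tilde x_i$ to the left, changes $D$ only if $i$ is the unique minimizer mod $k$. In that case $x_{i+1}-x_i>\tilde x_{i+1}-\tilde x_i$ and $\tilde x_i-\tilde x_{i-1}>x_i-x_{i-1}$. Both moves are then allowed, and both increase $D$ by $\rho$. So the rightward generator in $x$ and the leftward generator in $\tilde x$ act in the same way on $D$. Since $D+\bar h(\tilde x)$ depends on $\tilde x$ only through its gaps, stationarity gives $L_0\Gamma=\nu$.

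Thus $\Gamma(x(s))-\nu s$ is a martingale. As $\Gamma-\bar h$ is bounded, its variance rate in equilibrium is $\sigma_0^2/N^2\le CN^{-1/2}$. Doob's inequality gives, in equilibrium,
\begin{equation}\label{doob}
\E\sup\nolimits_{s\le T}\big|h_-(x(s))-h_-(x(0))-\nu s\big|^2\le CN .
\end{equation}
The symmetry $x_i(s)\mapsto-x_{-i}(T-s)$ gives the same bound for $h_+$.

For an arbitrary initial lift $y$, place an equilibrium copy $\tilde x$ below it, with $h_-(y)-1<h_+(\tilde x(0))\le h_-(y)$. By the monotone coupling, \eqref{doob} and (F6), with probability at least $1/2$ the process $h_-(x(s))-\nu s$ does not fall by $C\sqrt N$ before time $T$. By the strong Markov property, it falls by $iC\sqrt N$ with probability at most $2^{-i}$. The same argument bounds the rise of $h_+(x(s))-\nu s$, whose jumps are at most $1$. Now $h_-\le\bar h\le h_+$, and under $\pi$ the variable $(h_+-h_-)/\sqrt N$ has Gaussian tails. This proves the lemma for the TASEP, with some constant $c_0\le1$ in place of $c$.

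For general $L$, let $\lambda=\pm c_0/T$ and $Y:=\lambda(J_s-\bar js)$. Tilt the stationary law on $[0,s]$ by $\e^{\epsilon Y}$. The normalized law is a Doob transform, hence a controlled process. Denote its expectation by $\tilde\E$. Its relative entropy with respect to the stationary law is
\[
\mathcal H=H(m_0)+\int_0^s\alpha_r\,\d r=H(m_s)+\int_0^s\beta_r\,\d r .
\]
The function $\varphi_r(\eta):=\log\E^0_\eta\e^{\lambda J_{s-r}}$ solves \eqref{HJ}. By the monotone coupling, $|\nabla\Phi_r|\le|\lambda|k\le1$. Proposition~\ref{pE}(ii) and the entropy inequality give
\[
\tilde\E Y\le\pi(m_0\varphi_0)-\lambda\bar js+C\mathcal H\le\log\E^0_\pi\e^Y+C'\mathcal H .
\]
For $\epsilon=1/C'$ we conclude that $\log\E_\pi\e^{\epsilon Y}=\epsilon\tilde\E Y-\mathcal H\le C$. \qed

\pf{Proof of Theorem \ref{t3}.} The order of $\sigma^2$ is given by Proposition~\ref{pL2}. By Theorem~\ref{t2}, there is a fixed integer multiple $T'$ of $T$ with $d(T')\le1/8$. For the stationary process, define the block variables
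\[
U_i:=\big(J_{iT'}-J_{(i-1)T'}-\bar jT'\big)/T .
\]
They are centered, and $\E U_i^4\le C$ by Lemma~\ref{lM}. Their asymptotic variance is $s_N^2:=\sigma^2T'/T^2\asymp1$.

We realize them by the following coupling (see \cite{as}). Let $E_{i,\xi}$ be i.i.d.\ standard exponential variables, and let $F_i(\eta)$ be the $\xi$ which minimizes $E_{i,\xi}/P_{T'}(\eta,\xi)$. Then $F_i(\eta)$ has law $P_{T'}(\eta,\cdot)$, and
\[
\P\big(F_i(\eta)=F_i(\eta')\big)\ge\frac{\sum_\xi P_{T'}(\eta,\xi)\wedge P_{T'}(\eta',\xi)}{\sum_\xi P_{T'}(\eta,\xi)\vee P_{T'}(\eta',\xi)}\ge\frac12 .
\]
Take a stationary sequence with $\eta_{iT'}=F_i(\eta_{(i-1)T'})$, $i\in\Z$. Sample $U_i$ from its conditional law given the two end states, using a further independent uniform variable.

For $m\ge1$, define $U_i^{(m)}$ with the same maps and the same uniform variable, but starting at time $(i-m)T'$ from an independent sample of $\pi$ attached to $i$. The sequence $U_i^{(m)}$ is stationary and $m$-dependent. Each term has the law of $U_i$ and differs from it with probability at most $2^{1-m}$. Hence $\|U_i-U_i^{(m)}\|_2\le C2^{-m/4}$. The sequences $U_i^{(l+1)}-U_i^{(l)}$ are centered and $l$-dependent. Therefore, uniformly in $N$ and $q$,
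\begin{equation}\label{mdep}
q^{-1/2}\Big\|\sum_{i=1}^q\big(U_i-U_i^{(m)}\big)\Big\|_2\le C\sum_{l\ge m}\sqrt l\,2^{-l/4}=:\epsilon_m .
\end{equation}
In particular, the asymptotic variance $s_{N,m}^2$ of the $U_i^{(m)}$ satisfies $|s_{N,m}-s_N|\le\epsilon_m$.

Pass to a subsequence along which $s_N$ and all $s_{N,m}$ converge. The number of blocks $t_N/T'$ tends to infinity. For each large $m$, the central limit theorem for $m$-dependent arrays with bounded fourth moments (\cite{orey}; cf.\ \cite{ps}, Lemma~7.1) shows that the normalized partial sums of the $U_i^{(m)}$ tend to Brownian motion with variance $\lim s_{N,m}^2$. Letting $m\to\infty$ in \eqref{mdep} proves the stationary case, since incomplete blocks are negligible by Lemma~\ref{lM}.

From an arbitrary initial state, the law at time $T$ has density at most $M(T)\le C$. The centered current during the next $\sqrt{Tt_N}$ units of time is therefore negligible, because it is so in equilibrium. After that time the law is $o(1)$ from $\pi$ in total variation. \qed

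\section{Proofs of Propositions \ref{pT} and \ref{pB}--\ref{pS}}

Proposition~\ref{pT} rests on two lemmas about the lifted TASEP. The first bounds the kernel unless the heights have grown too fast. The second shows that such growth is unlikely. In both, $t=\tau T$ and $N^{-1/4}\le\tau\le1$.

\begin{lemma}\label{lK}
For each $C_1$ there is $C_2$ with the following property. If $s:=(h_+(x)-h_-(y)-\chi t)/\sqrt N\le C_1/\tau$, then
\[
P^0_t(y,x)\le\rho^k\br^n(1+|s|)^{-2}\exp(C_2\tau^{-4}).
\]
\end{lemma}

\noindent{\it Proof.} Constants may depend on $C_1$. We may assume $x\ge y$, so that $s\ge-N$. In (F2) take $z=(-\rho)^k\br^n\zeta$ with $|\zeta|=\frac14(1+|s|)^{-2}\ge cN^{-2}$. Put $u:=-w/\rho$ and $v:=(1+w)/\br$. Then
\begin{equation}\label{uv}
\rho u+\br v=1,\qquad v-u=(w+\rho)/\chi,\qquad \chi|u-v|^2=\rho|u|^2+\br|v|^2-1 .
\end{equation}
The equation $Q(w)=z$ reads $u^kv^n=\zeta$, so its roots satisfy $|u|\asymp|v|\asymp1$. For a small constant $a_0>0$,
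\begin{equation}\label{strip}
|z/Q(w)|\le2|\zeta|\big(1+({\rm Im}\,w)^2\big)^{-N/2}\qquad\mbox{if }|\Re w+\rho|\le a_0/\sqrt N .
\end{equation}
By Rouch\'e's theorem, the roots form a set $\cR$ of $k$ points to the right of this strip and a set $\cL$ of $n$ points to its left. They are simple, because $Q'/Q=N(w+\rho)/(w(1+w))$.

Let $\Xi(w):=\sqrt N|w+\rho|$ and $\theta(w):=\log|v/u|$. At a root,
\begin{equation}\label{mod}
|u|=|\zeta|^{1/N}\e^{-\br\theta},\qquad |v|=|\zeta|^{1/N}\e^{\rho\theta}.
\end{equation}
By \eqref{uv}, $\chi|u-v|^2\le\rho\e^{-2\br\theta}+\br\e^{2\rho\theta}-1$. It follows that $\sqrt N|\theta|\asymp\Xi\ge a_0$. The same inequality keeps $\theta$ non-zero as $\zeta\to0$, when $\cR$ tends to $0$ and $\cL$ to $-1$. So $\theta>0$ on $\cR$ and $\theta<0$ on $\cL$. For every complex $w$, \eqref{uv} and concavity of the logarithm give $|u^kv^n|\le\exp(C\Xi^2)$. Jensen's formula centered at $-\rho$ then yields
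\begin{equation}\label{count}
\#\{w\in\cR\cup\cL:\Xi(w)\le a\}\le Ca^2,\qquad a>0 .
\end{equation}

By the Cauchy--Binet formula, \eqref{BL} is the sum, over $k$-element sets $W$ of roots, of
\[
\mathcal T(W):=\Psi_y(W)\Psi_x^*(W)\prod_{w\in W}\frac{z\e^{tw}}{Q'(w)},
\]
where $\Psi_y(W):=\det[w^j(1+w)^{c_j}]$ and $\Psi^*_x(W):=\det[w^{-i}(1+w)^{-b_i-1}]$. Up to a factor independent of $x$ and $W$, we have $\Psi_x^*=\Psi_{\check x}$, where $\check x_j:=-x_{-j}-1$. Also $h_-(\check x)=-h_+(x)-\rho$. Estimates of ratios of $\Psi$ therefore apply to $\Psi^*$ as well.

\pf{Step 1: packed configurations.} Let $y^\circ,x^\circ$ be lifts with $c_1=\dots=c_k=c^\circ$ and $b_1=\dots=b_k=b^\circ$. Choose them so that $|h_-(y^\circ)-h_-(y)|\le1$ and $|h_+(x^\circ)-h_+(x)|\le1$. Then
\begin{equation}\label{bc}
\rho(b^\circ-c^\circ+n+1)=h_+(x^\circ)-h_-(y^\circ)+1=\chi t+s\sqrt N+O(1).
\end{equation}
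Below, $r$ runs over $\cR$ and $l$ over $\cL$. Put $V:=\prod|1+r|$. We have $\prod|r|\prod|l|=|z|$ and $V^n\prod|r|^k=|z|^k$, so $\prod|l|^k=V^n$. For $y^\circ,x^\circ$ both determinants are of Vandermonde type, and the term $W=\cR$ has modulus
\[
|\mathcal T^\circ|=\frac{|z|\,V^{n+c^\circ-b^\circ-1}\exp(t\sum\Re r)}{\prod|l|\ \prod|r-l|}.
\]

Let $F$ be analytic, with bounded derivative, on and to the right of a vertical line in the strip \eqref{strip}. The argument principle and integration by parts give
\[
\sum_rF(r)-kF(0)=\pm\frac1{2\pi{\rm i}}\int F'(w)\log\big(1-z/Q(w)\big)\,\d w
\]
along that line. There is a similar formula for $\sum_lF(l)-nF(-1)$. We use these formulas three times, together with \eqref{strip}.

First, $F=\log(1+w)$ gives $|\log V|\le C|\zeta|N^{-1/2}$. In particular $\prod|l|\asymp1$.

Second, take $F=w-\br\log(1+w)$ and the line $\Re w=-\rho$. Since $\int(Q'/Q)\log(1-z/Q)\,\d w=0$, we may replace $F'$ by $F'+\rho Q'/(NQ)=(w+\rho)^2/(w(1+w))$. This gives $|\sum\Re r-\br\log V|\le CN^{-3/2}$.

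Third, apply both formulas to $\log(w-w')$, on the two edges of the strip. There $|w-w'|^{-2}\le CN$, so the double integral is bounded. Thus $\prod|r-l|\asymp V^n\prod|l|^k=V^{2n}$.

With \eqref{bc}, these estimates give
\[
|\mathcal T^\circ|\le C|z|V^{c^\circ-b^\circ-n-1+\br t}\le C|z|\exp\big(C|\zeta|(1+|s|)\big)\le C|z| .
\]

\pf{Step 2: the term $W=\cR$.} Let $S$ be the random walk on $\Z^2$ with steps $(1,0)$ and $(0,1)$, taken with probabilities $\rho$ and $\br$. Its height $h(a,b):=\rho b-\br a$ is a centered walk. For a root $w$, the function $f_w(a,b):=u^av^b$ is harmonic for $S$, and a shift by $(k,n)$ multiplies it by $\zeta$. By \eqref{mod},
\begin{equation}\label{fw}
|f_w(a,b)|=|\zeta|^{(a+b)/N}\e^{\theta(w)h(a,b)} .
\end{equation}
Let $D_y:=\{(a,b):b<c_a\}$. The walk leaves $D_y$ a.s., at a point $S_{\rm exit}$ of the form $(j,c_j)$, whose height is $h_j(y)$. For $r\in\cR$ the martingale $f_r(S)$ is bounded until then. Hence
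\begin{equation}\label{stop}
f_r(p)=\E_pf_r(S_{\rm exit}),\qquad p\in D_y .
\end{equation}

Let $y'$ be obtained from $y$ by one jump of the particle $j$, and put $p=(j,c_j)\in D_{y'}$. Use \eqref{stop} for $D_{y'}$ to expand the $j$th column of $\Psi_y(\cR)$. Only the exit points $p+(0,1)+m(k,n)$ contribute to the determinant, and they are reached from below. Therefore
\[
\Psi_y(\cR)=\Big(1+\sum_{m\ge1}\zeta^mq_m\Big)\Psi_{y'}(\cR),
\]
where $q_m:=\P_p\big(S_{mN}=p+m(k,n),\ S_0,\dots,S_{mN}\in D_{y'}\big)$. As $|\zeta|\le1/4$ and $\Psi_{y^\circ}(\cR)\ne0$, none of the $\Psi_y(\cR)$ vanishes.

Now let $y\le y'$ with $h_-(y')-h_-(y)\le1$, and join them by a sequence of jumps. We claim that the sum of $q_m$ over these jumps is at most $C$. View each path counted by $q_m$ as a loop on the cylinder $\Z^2/(k,n)\Z$. This loop lies in $D_{y'}$ but not in $D_y$. It determines the jump, which is the first one after which the region contains the loop. Re-root the loop at its first point with $a+b\equiv0$ mod $N$. This map preserves weights. It is injective, because the jump determines the value of $a+b$ mod $N$ at the old root.

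The new root can be written as $(-i,i)$, and it has height $i$. Fix the sequence of steps, and let $\omega$ be the oscillation of the height along it. The loop is not in $D_y$, so $i\ge h_-(y)-\omega$. It is in $D_{y'}$ and visits every column, so $i\le h_-(y')+\omega$. Thus the sum of the $q_m$ is at most
\[
\E_0\big[2\omega+2;\ S_{mN}=m(k,n)\big]\le C,
\]
since the event has probability at most $C/\sqrt{mN}$, and given it $\omega$ has mean at most $C\sqrt{mN}$ by (F6).

It follows that $|\Psi_y(\cR)|\asymp|\Psi_{y'}(\cR)|$. Compare the original $y$ and $y^\circ$ with $y\wedge y^\circ$, and do the same for $\check x$. We obtain $0<|\mathcal T(\cR)|\le C|z|$.

\pf{Step 3: exchange of roots.} For $l\in\cL$ there is a unique combination $g=\sum_r\gamma(l,r)f_r$ which agrees with $f_l$ at all the points $(j,c_j)$. Writing $h_-=h_-(y)$, we claim that
\begin{equation}\label{coef}
|\gamma(l,r)|\le C\e^{(\theta(l)-\theta(r))h_-}.
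\end{equation}
Every point $p=(a,b)$ with $h(p)<h_-$ lies in $D_y$. There \eqref{fw} and \eqref{stop} give
\begin{equation}\label{gb}
|g(p)|=|\E_pf_l(S_{\rm exit})|\le|\zeta|^{(a+b)/N}\e^{\theta(l)h_-}.
\end{equation}
Let $u,v$ correspond to $r$. Let $\psi$ be a smooth function equal to $1$ near $-\infty$ and to $0$ near $+\infty$. For $F$ on the cylinder, consider the finite sum
\[
\mathcal Z(F):=\sum_pF(p)\big[\rho u\,\psi(h(p)+\br)+\br v\,\psi(h(p)-\rho)-\psi(h(p))\big].
\]
The function $F=f_{r'}/f_r$ satisfies $F(p)=\rho uF(p+(1,0))+\br vF(p+(0,1))$. By summation by parts, a compactly supported change of $\psi$ does not affect $\mathcal Z(F)$. Translating $\psi$ by $\br$ is such a change, and it multiplies $\mathcal Z(F)$ by $(r'/r)^{\pm1}$. So $\mathcal Z(F)=0$ for $r'\ne r$. The cylinder has $N$ points per unit of height, and telescoping gives $\mathcal Z(1)=N\chi(v-u)$. Thus
\[
\gamma(l,r)=\frac{\mathcal Z(g/f_r)}{N\chi(v-u)} .
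\]
Put $\ell:=1/|v-u|\ge c$, and let $\psi$ be a fixed profile rescaled to vary on $[h_--2-\ell,h_--2]$. By Taylor's formula the bracket is $\chi(u-v)\psi'+O(\ell^{-2})=O(\ell^{-2})$. It is supported on at most $CN\ell$ points. At these points $|g/f_r|\le C\e^{(\theta(l)-\theta(r))h_-}$, by \eqref{gb} and $\theta(r)\le C/\ell$. This proves \eqref{coef}.

\pf{Step 4: summation.} Let $W$ arise from $\cR$ by replacing $m$ roots with roots from $\cL$. Then $\Psi_y(W)/\Psi_y(\cR)$ is, up to sign, the corresponding $m\times m$ minor of $\gamma$. Use Hadamard's inequality for $y$ and for $\check x$, and note that $|Q/Q'|\asymp1/(\sqrt N\,\Xi)$. With $\Delta:=h_+(x)-h_-(y)+\rho$, we get
\[
\frac{|\mathcal T(W)|}{|\mathcal T(\cR)|}\le(Cm)^m\prod_{l\in W\setminus\cR}\frac{\e^{t\Re l-\theta(l)\Delta}}{\Xi(l)}\prod_{r\in\cR\setminus W}\frac{\Xi(r)}{\e^{t\Re r-\theta(r)\Delta}} .
\]
Let $\mu:=|\zeta|^{2/N}$. From $2\Re w+1=\br^2|v|^2-\rho^2|u|^2$ and \eqref{mod}, all roots satisfy $\Re w={\rm const}+\mu F(\theta)$, where
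\[
F(0)=0,\qquad F'(\theta)=\chi\big(\br\e^{2\rho\theta}+\rho\e^{-2\br\theta}\big)\ge\chi+c\theta^2 .
\]
The constant cancels between the two products. Moreover,
\[
\Delta-\mu\chi t\le\sqrt N\big(s+1+\log(1/|\zeta|)\big)\le C\sqrt N/\tau .
\]
So each of the $2m$ exchanged roots contributes an exponential factor of at most $\exp(C\Xi/\tau-c\tau\Xi^3)$. By \eqref{count}, the $i$th smallest value of $\Xi$ is at least $c\sqrt i$. Hence $m^m$ is at most the product of $C\Xi$ over the exchanged roots. Consequently
\[
\sum_W|\mathcal T(W)|\le C|z|\prod_{w\in\cR\cup\cL}\big(1+C\Xi^2\exp(C\Xi/\tau-c\tau\Xi^3)\big).
\]
For a large constant $C'$, there are at most $C\tau^{-2}$ factors with $\Xi\le C'/\tau$, each at most $\exp(C\tau^{-2})$. The other factors are at most $1+C\e^{-\Xi}$, and their product is bounded by \eqref{count}. Since $|z|\le\rho^k\br^n(1+|s|)^{-2}$, the lemma follows. \qed

\begin{lemma}\label{lD}
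There are $C_0,\tau_0>0$ such that for $\tau\le\tau_0$, any initial lift $y$ and any label $i$,
\[
\P\big(h_i(x(t))>h_-(y)+\chi t+C_0\sqrt N/\tau\big)\le\exp(-c\tau^{-4}).
\]
\end{lemma}

\noindent{\it Proof.} Put $\Delta:=\sqrt N/\tau=N^2/t=\tau^{-4/3}t^{1/3}$. Note that $\Delta\le N^{3/4}$ and $t\ge N^{5/4}$. The time $\mathsf T(i,b)$ at which $x_i-i$ reaches $b>c_i$ satisfies
\[
\mathsf T(i,b)=\mathsf T(i,b-1)\vee\mathsf T(i+1,b)+\omega(i,b).
\]
The weights $\omega$ are standard exponential, $(k,n)$-periodic and otherwise independent. The event in the lemma is $\{\mathsf T(i,b)\le t\}$, where $b$ is the least integer for which $h(i,b)$ exceeds the given level.

Let $h_j(y)=h_-(y)$, and pass to the coordinates $e=(e_1,e_2):=(j-i,b-c_j-1)$. The positive quadrant lies in the region $b>c_i$, and
\[
\br e_1+\rho e_2=\chi t+C_0\Delta+O(1).
\]
By periodicity we may assume that $e=t(\rho^2,\br^2)+O(N)$. Then, if $C_0$ is large,
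\[
g(e)=\chi^{-1}\big[\br e_1+\rho e_2-(\br\sqrt{e_1}-\rho\sqrt{e_2})^2\big]\ge t+\Delta .
\]
Let $U$ be the set of points within distance $\delta N/3$ of the line $\R e$. The period $(-k,n)$ is at distance at least $\delta N$ from this line, so the weights in $U$ are i.i.d. Also $\mathsf T(i,b)\ge G^U$, the last passage time from $0$ to $e$ inside $U$. It suffices to bound $\P(G^U\le g(e)-\Delta)$ in an i.i.d.\ environment.

Let $\partial^\pm$ be up-right lattice paths staying within distance $2$ of the two lines at distance $\delta N/4$ from $\R e$. Let $g_e$ be the linear function tangent to $g$ at $e$, and let $p^*$ be a point of $\partial^+$ nearest to $2e$. By the curvature of $g$, we have $g_e(p^*)-g(p^*)\ge3\epsilon\Delta$ for a constant $\epsilon\in(0,1/2)$.

Consider the event that some $p\in\partial^+$ with $0\le p\le e$ has $G(0,p)>g_e(p)-\epsilon\Delta$. Take the first such $p$, and let $p^+$ be its successor on $\partial^+$. The weights above and to the right of $p^+$ are independent of this choice. By (F4), with conditional probability at least $1/2$ we have $G(p^+,p^*)\ge g_e(p^*-p)-Ct^{1/3}$. So the event has probability at most
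\[
2\,\P\big(G(0,p^*)\ge g(p^*)+2\epsilon\Delta-Ct^{1/3}\big)\le1/8,
\]
provided $\tau_0$ is small. The same holds for $\partial^-$. By reflection, it also holds with $G(p,e)$ and $g_e(e-p)$ in place of $G(0,p)$ and $g_e(p)$.

Every path from $0$ to $e$ which leaves $U$ meets $\partial^+\cup\partial^-$. Hence, with probability at least $1/2$, all such paths have weight at most $g(e)-2\epsilon\Delta$. This event is decreasing in the weights. Harris' inequality and (F4) give
\[
\P\big(G^U\le g(e)-2\epsilon\Delta\big)\le2\,\P\big(G(0,e)\le g(e)-2\epsilon\Delta\big)\le C\exp(-c\tau^{-4}).
\]
Decreasing $\tau_0$ and $c$ removes the prefactor. \qed

\pf{Proof of Proposition \ref{pT}.} Let $N^{-1/4}\le\tau\le\tau_0$ and $t=\tau T$. Call a time step of length $t$, from $y$ to $x$, {\it regular} if
\[
h_+(x)\le h_-(y)+\chi t+(C_0+1)\sqrt N/\tau .
\]
The values of $h_+$ on the lifts of a given $\xi\in\Omega$ form a progression with difference $1$, and $\pi_*\asymp\sqrt N\rho^k\br^n$. Summing Lemma~\ref{lK} over these lifts, we find $C_3$ such that
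\begin{equation}\label{reg}
\P_y(\mbox{the step is regular and ends at }\xi)\le\pi_*\exp(C_3\tau^{-4}).
\end{equation}

For a site $a$, let $\hat h(a):=\rho a-\min\{i:x_i\ge a\}$. This function is $N$-periodic, has increments $\rho-\eta(a)$, and has maximum $h_+(x)$. If $\hat h(a)$ exceeds a given level, then so does $h_i(x)$, where $i$ is the largest integer for which $\rho a-i$ exceeds that level. Thus Lemma~\ref{lD} applies to $\hat h(a)$ too.

Take a grid of sites with mesh $\lceil\epsilon\tau^2N\rceil$. Call a configuration {\it rough} if $\hat h$ rises by more than $\sqrt N/\tau$ from some grid point before the next one. By (F6),
\[
\pi(\mbox{rough})\le C\epsilon^{-1}\tau^{-2}\exp(-c\tau^{-4}/\epsilon).
\]
At the end of an irregular step, either the configuration is rough or $\hat h$ exceeds the level of Lemma~\ref{lD} at a grid point.

Run the process for a time $t'$, then for $q$ steps of length $t$, then again for a time $t'$. If some step is regular, use \eqref{reg} and the invariance of $\pi$. Otherwise, bound the final transition by $\pi_*M_0(t')$, and use that all laws after time $t'$ have density at most $M_0(t')$. This gives
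\[
M_0(2t'+qt)\le q\e^{C_3\tau^{-4}}+qM_0(t')^2\pi(\mbox{rough})+M_0(t')\big(C\epsilon^{-1}\tau^{-2}\e^{-c\tau^{-4}}\big)^q .
\]
Put $C_4:=C_3+1$. Choose $\epsilon$ small and $q$ large in terms of $C_4$, and then $\tau_1\le\tau_0$ small. For $N^{-1/4}\le\tau\le\tau_1$ we obtain
\[
\log M_0(t')\le C_4(\tau/4)^{-4}\quad\Longrightarrow\quad\log M_0(2t'+q\tau T)\le C_4\tau^{-4}.
\]
For $\tau<N^{-1/4}$ we trivially have $\log M_0(0)\le N\le C_4\tau^{-4}$. Induction from $\tau/4$ to $\tau$ shows that $\log M_0(2q\tau T)\le C_4\tau^{-4}$ for all $\tau\le\tau_1$. Since $M_0$ is non-increasing, the proposition follows. \qed

\pf{Proof of Proposition \ref{pB}.} Let $\tilde A$ be $A$ minus the generator of the TASEP jump from $0$ to $1$. Let $f(\eta):=\sum_\xi\tilde A(\xi,\eta)$ be its column sums. By (A2), the translates of $f$ sum to zero on every large ring. So, in the expansion of $f$ in monomials $\prod_{x\in I}\eta(x)$, the coefficients sum to zero over each translation class of sets $I$. Hence $f=g-g^+$ for a local function $g$, where $g^+(\eta):=g(\eta(\cdot+1))$.

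By (A3) and conservation of particles,
\[
0=\nu_p(\tilde AX)=\nu_p(fX)=-\sum_x{\rm Cov}_{\nu_p}(g,\eta(x))=-p(1-p)\frac{\d}{\d p}\nu_p(g).
\]
After subtracting a constant from $g$, we have $\nu_p(g)=0$ for all $p$. Fix an interval on which $g$ depends. Then $g$ sums to zero over each set $\Sigma$ of configurations of this interval with a given number of particles. Put $D(\xi,\eta):=g(\eta)/|\Sigma|$ if $\xi$ and $\eta$ lie in the same $\Sigma$, and $D(\xi,\eta):=0$ otherwise. The matrix $D$ has zero row sums and column sums $g$. Let $D^+$ be its translate by one site. Then $\tilde A-D+D^+$ has zero row and column sums, and its translates add up to $L-L_0$. \qed

\pf{Proof of Proposition \ref{pL2}.} By (F1) and \eqref{RT}, $\trel^0\le CT$. Fix a constant $\tau\in(0,1]$ with $\tau T\le\tmix^0(1/4)/2$. Since $2d_0(\tau T+t)\le M_0(\tau T)^{1/2}\|P^0_t-\pi\|$, Proposition~\ref{pT} gives $\tmix^0(1/4)\le\tau T+C\trel^0$. So $\trel^0\asymp T$.

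Let $t=\trel^0$, $\pi(f)=0$ and $\|f\|_2=1$. Put $f_s:=P_s^*f$, $g_s:=P^0_{t-s}f_t$ and $a:=\|f_t\|_2$. Then
\[
\frac{\d}{\d s}\pi(f_sg_s)=\pi(f_sBg_s),\qquad 2\int_0^t\cE(f_s)\,\d s=1-a^2,\qquad 2\int_0^t\cE_0(g_s)\,\d s\le a^2 .
\]
By \eqref{forms} and \eqref{sector}, $a^2\le a/2+Ca\sqrt{1-a^2}$. Hence $a\le1-c$, and $\trel\le C\trel^0$. Exchanging the roles of $L$ and $L_0$ gives the converse.

Let $G=g+X$ and $G_0=g_0+X$ satisfy $LG=L_0G_0=\bar j$. The function $f:=G-G_0$ solves $L_0f=-BG$. Thus $\cE_0(f)=\pi(fBG)$, and \eqref{forms}--\eqref{sector} give $\cE_0(f)\le C\cE(G)$. It follows that $\cE_0(G_0)\le C\cE(G)$. The equation $Lf=-BG_0$ gives the converse in the same way. Now use (F3). \qed

\pf{Proof of Proposition \ref{pE}.} We omit $s$ and write $m=m(\eta)$, $m'=m(\eta')$. Sums without an index are over $\eta\ne\eta'$.

(i) Invariance of $\pi$ gives $\sum(m-m')L=0$. Hence $\alpha-\beta=\pi_*\sum mLu\log(m'/m)$, which is the derivative of $H(m_s)$. Since $\phi(u)\ge(\sqrt u-1)^2$, we have
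\[
\pi_*\sum L(\sqrt{mu}-\sqrt m)^2\le\alpha,\qquad \pi_*\sum L(\sqrt{mu}-\sqrt{m'})^2\le\beta .
\]
These imply $\cE(\sqrt m)\le\alpha+\beta$.

(ii) By \eqref{HJ}, the time derivative of the expectation is
\begin{equation}\label{der}
\pi_*\sum mL(u-1)\nabla\Phi+\pi(mB\Phi)-\mathcal G,\qquad
\mathcal G:=\pi_*\sum mL_0\big(\e^{\nabla\Phi}-1-\nabla\Phi\big).
\end{equation}
For $|a|\le\kappa$ we have $\e^a-1-a\ge a^2/(3\kappa)$. In a cell $K$, $(\osc_K\Phi)^2$ is at most $C$ times the sum of $(\nabla\Phi)^2$ over the TASEP jumps in $K$. Also $\max_Km\le2\min_Km+2(\osc_K\sqrt m)^2$. With \eqref{forms} and (i), this gives
\[
\mathcal S:=\pi_*\sum\nolimits_K(\max\nolimits_Km)(\osc_K\Phi)^2\le C\kappa\mathcal G+C\kappa^2(\alpha+\beta).
\]
Since $|u-1|\le2|\sqrt u-1|+(\sqrt u-1)^2$, the first term of \eqref{der} is at most $C\sqrt{\alpha\mathcal S}+C\kappa\alpha$. Since $\osc_Km\le2\max_K\sqrt m\ \osc_K\sqrt m$, the second is at most $C\sqrt{(\alpha+\beta)\mathcal S}$ by \eqref{sector}. So \eqref{der} is at most
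\[
C\sqrt{\kappa(\alpha+\beta)\mathcal G}+C\kappa(\alpha+\beta)-\mathcal G\le C\kappa(\alpha+\beta),
\]
and we integrate in time. \qed

\pf{Proof of Proposition \ref{pS}.} (i) Let $|\eta-\xi|$ be half the Hamming distance, and put
\[
\e^{\varphi(\eta)}:=\sum\nolimits_\xi m(\xi)N^{-3|\eta-\xi|}\ge m(\eta).
\]
At most $N^{2i}$ configurations are at distance $i$ from a given one, so $\pi(\e^\varphi)\le2$. The function $\varphi$ is $(3\log N)$-Lipschitz for this distance. The basic coupling shows that $\log P_s^0\e^\varphi$ is too.

(ii) Call $\eta,\eta'$ {\it close} if they have lifts with $|x_i-x_i'|\le1$ for all $i$. The monotone coupling preserves closeness. So $\varphi$ is $2$-stable as soon as it differs by at most $2$ on close pairs.

Let $\ell:=N^{0.7}$. Divide the ring into arcs $I_1,\dots,I_{2q}$ with lengths in $[\ell,2\ell]$, so that $q\le N^{0.3}$. Let $y_i$ be the number of particles in $I_{2i-1}\cup I_{2i}$, and let $\ell_i$ be the length of this set. Let $\mathcal A$ be the $\sigma$-field generated by the $y_i$. Let $\mathcal B$ be generated by the particle numbers in the sets $I_{2i}\cup I_{2i+1}$. Denote conditional $\pi$-expectations by subscripts, and define
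\[
g:=(m_{\mathcal B})_{\mathcal A},\qquad \psi:=\big(\delta\ell/2-\max_i|y_i-\rho\ell_i|\big)_+,\qquad \varphi:=\psi\wedge\log(1+g).
\]
Clearly $\pi(\e^\varphi)\le2$. Conditioning decreases relative entropy, and (F5) tensorizes. Hence
\[
\pi\Big(m\log\frac mg\Big)\le\pi\Big(m\log\frac m{m_{\mathcal A}}\Big)+\pi\Big(m\log\frac m{m_{\mathcal B}}\Big)\le C\ell^2\cE(\sqrt m).
\]
We have $\varphi=\log(1+g)$ unless $\psi<N^{0.05}+1$. By (F6) this exceptional event has $\pi$-probability at most $\e^{-c\ell}$. Since $m,g\le\exp(N^{0.05})$, it follows that $\pi(m\log g)\le\pi(m\varphi)+1$. This proves the bound on $H(m)$.

It remains to compare close configurations $\eta,\eta'$. Passing from one to the other moves at most one particle across each bond, so $|\psi(\eta)-\psi(\eta')|\le2$. If either value of $\psi$ is zero, both values of $\varphi$ lie in $[0,2]$. Otherwise all the ratios $y_i/\ell_i$ are bounded away from $0$ and $1$.

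In the latter case, let $z=(z_1,\dots,z_{2q})$ list the particle numbers in the arcs. Then $g(\eta)$ is the mean of $m_{\mathcal B}$ under the law
\[
p_\eta(z)=\prod_{i=1}^q\binom{|I_{2i-1}|}{z_{2i-1}}\binom{|I_{2i}|}{z_{2i}}\binom{\ell_i}{y_i}^{-1},\qquad z_{2i-1}+z_{2i}=y_i .
\]
Map $z$ to $z'$ by making, between each $I_{2i}$ and $I_{2i+1}$, the transfer of at most one particle which occurs from $\eta$ to $\eta'$. This map is injective, produces the numbers $y_i$ of $\eta'$, and does not change $m_{\mathcal B}$.

Suppose that every $z_j$ is within $\ell^{0.55}$ of its mean under $p_\eta$. Adding a particle to an arc $I_j$ of the $i$th pair multiplies the $i$th factor by
\[
\frac{|I_j|-z_j}{z_j+1}\cdot\frac{y_i+1}{\ell_i-y_i}=1+O(\ell^{-0.45}),
\]
and removing one is similar. As $q\ell^{-0.45}\le N^{-0.015}$, we get $p_\eta(z)\le2p_{\eta'}(z')$. By (F6), the remaining $z$ have total probability at most $Cq\exp(-cN^{0.07})\le\exp(-N^{0.05})$. Therefore $g(\eta)\le2g(\eta')+1$. By symmetry, $\log(1+g)$ differs by at most $\log2$ at $\eta$ and $\eta'$. Hence $|\varphi(\eta)-\varphi(\eta')|\le2$. \qed

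\end{document}
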